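\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\ft}{\mathfrak{t}}

\newtheorem{dummy}{}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
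\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem*{mainresult}{Main Result}
\theoremstyle{definition}
\newtheorem{remark}[dummy]{Remark}

\title{Jet Schemes and the Mellin-Barnes Integral of a Fano Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The analytic continuation behind the Landau-Ginzburg/Calabi-Yau correspondence for the quintic comes from a Mellin-Barnes integral built out of $\Gamma(\sigma)^5$. We construct the corresponding function for every Fano manifold $X$ with $-K_X=rH$, where $H$ is very ample and $r\geq 2$. It is a Gauss-type limit of equivariant volumes of jet schemes of the cone over $X$, and we prove that it equals the Laplace transform of the Gromov-Witten central charge of $\cO_X$. No group action, mirror, or convexity is assumed. It follows that the central charge is log-concave, and that jet schemes compute the expansion at the Landau-Ginzburg point of a period of any smooth anticanonical hypersurface in $X$.
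\end{abstract}

\maketitle

\section{Introduction}

Global mirror symmetry predicts that Gromov-Witten generating series, which are defined near a large radius limit, continue to other points of a moduli space and acquire a new geometric meaning there. For the quintic threefold, this prediction is now largely a theorem. The Landau-Ginzburg/Calabi-Yau correspondence was established in genus zero by Chiodo and Ruan \cite{CR}, in genus one by Guo and Ross \cite{GR}, and recently in all genera \cite{GJR,Fermat}. The behavior at the conifold point is known as well \cite{CGYZ}.

The genus-zero input to these results is a single meromorphic function attached to the ambient space $\bP^4$, namely $\Gamma(\sigma)^5$. Its polar parts at $\sigma=0,-1,-2,\dots$ encode Gromov-Witten invariants, its values at $\sigma=\frac15,\frac25,\dots$ give the Landau-Ginzburg $I$-function, and a Mellin-Barnes integral connects the two. Similar functions can be written down for complete intersections in toric varieties. To go beyond such examples, one needs a construction that does not start from a hypergeometric formula.

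Givental \cite{GiventalHG} proposed that solutions of the quantum differential equation should be equivariant volumes of infinite-dimensional spaces of holomorphic discs. In this picture, the Gamma class $\hG_X$ is the regularized contribution of the constant discs (see \cite[Section 1.1]{GGI}), and the total volume should be the central charge $Z(t)$ of $\cO_X$, which Iritani calls the quantum volume \cite{Iritani}. We show that the picture becomes a theorem when discs are replaced by jets.

\begin{mainresult}[Theorem \ref{thm:main}]
Let $X\subset\bP(V)$ be an $n$-dimensional Fano manifold with $-K_X=rH$ and $r\geq 2$. Let $M_k$ be the closure of the space of jets $x_0+x_1z+\dots+x_{k-1}z^{k-1}$ on the punctured cone over $X$, and let $\vol_\sigma(M_k)$ be its equivariant volume when $x_j$ has weight $\sigma+j$. Then, for $\mathrm{Re}\,\sigma>0$,
\[
\lim_{k\to\infty}(k-1)!^{\,n+1}\,k^{r\sigma}\,\vol_\sigma(M_k)=\int_\bR \re^{-\sigma t}Z(t)\,dt,
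\]
and $\log Z$ is a concave function on $\bR$.
\end{mainresult}

For $X=\bP^n$, this is the $(n+1)$st power of Gauss's limit formula for $\Gamma(\sigma)$. In general, the theorem has three features worth pointing out. First, the left side is computed from the equations of $X$ by commutative algebra, while the right side is built from virtual counts of rational curves. The curves may be obstructed, and the cone need not be a complete intersection. Second, the mirror symmetric Gamma conjecture \cite{IritaniGamma} would express $Z$ as an integral $\int\re^{-W}$ with $W$ convex, and so it predicts log-concavity. We obtain this without a mirror. Third, the values of the limit at $\sigma\in\frac1r\mathbb Z$ give the expansion at the Landau-Ginzburg point of a period of the anticanonical Calabi-Yau hypersurface (Corollary \ref{cor:lg}), just as they do for the quintic.

The closest earlier work concerns spaces with large symmetry groups. For toric varieties, see \cite{GiventalHG,CPZ} for volumes of spaces of discs and \cite{AK,AS} for arc schemes. For flag varieties, Braverman \cite{Braverman} identified the $J$-function with equivariant volumes of spaces of based quasimaps.

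Our result falls short of a full Landau-Ginzburg/Calabi-Yau correspondence beyond the toric setting. It concerns genus zero only, it does not attach an enumerative theory to the Landau-Ginzburg point, and it excludes index one.

\subsection{Plan of the Paper}

Section \ref{sec:recap} reviews central charges and equivariant volumes. In Section \ref{sec:jets}, we state the theorem, reduce it to a local statement at each pole of $\vol_\sigma(M_k)$, and derive the Landau-Ginzburg expansion. The local statement occupies the rest of the paper. We construct a finite-dimensional model in Section \ref{sec:arcs}, control its dependence on $k$ in Section \ref{sec:limit}, and compare it with stable maps in Section \ref{sec:maps}.

\section{Recapitulation of Central Charges and Equivariant Volumes}\label{sec:recap}

Throughout, $X\subset\bP(V)$ is a smooth connected complex projective variety of dimension $n\geq1$, with hyperplane class $H$ and $-K_X=rH$ for an integer $r\geq2$. We set $N=\dim V$ and $c=N-n-1$. Enlarging $V$ if necessary, we assume $c\geq1$. The letter $C$ denotes positive constants that depend only on $X\subset\bP(V)$ and may change from line to line.

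\subsection{Review of the Central Charge}

Set $J_0=1$ and, for $d\geq 1$,
\[
J_d(z):=\sum_{H\cdot\beta=d}\ev_*\left(\frac{[\M_{0,1}(X,\beta)]^\vir}{z(z-\psi)}\right).
\]
The Gamma class is $\hG_X:=\prod_i\Gamma(1+\delta_i)$, where the $\delta_i$ are the Chern roots of $T_X$. Up to normalization, the central charge of $\cO_X$ is
\[
Z(t):=\sum_{d\geq0}\int_X\re^{t(H-d)}\,\hG_X\,J_d(-1).
\]
It solves the quantum differential equation and is an entire function of $t$; see \cite{GGI}. For $X=\bP^n$, it is the sum of the residues of $\re^{\sigma t}\Gamma(\sigma)^{n+1}$.

\subsection{Review of Equivariant Volumes}

Give the coordinates of an affine space positive weights, and let $M$ be a homogeneous closed subscheme of pure dimension. Its equivariant volume is
\[
\vol(M):=\lim_{\epsilon\to0^+}\epsilon^{\dim M}\sum_{\mu}\re^{-\epsilon \mu}\dim\cO(M)_\mu.
\]
The volume depends additively on the cycle of $M$, and it is unchanged by flat limits under rescalings of the coordinates. If $M$ is a cone, degenerating to a monomial ideal gives
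\begin{equation}\label{eq:monomial}
\vol(M)=\sum_{|S|=\dim M}\frac{m_S}{\prod_{y\in S}\wt(y)},\qquad m_S\geq0,\quad\sum_Sm_S=\deg M,
\end{equation}
where $S$ runs over sets of coordinates. We need the following two facts about log-concavity.

\begin{theorem}[Okounkov \cite{Okounkov}, Pr\'ekopa \cite{Prekopa}]\label{thm:logconcave}
Let $M$ be an irreducible cone with a second grading that acts nontrivially on $\bP(M)$. Give a function of bidegree $(a,m)$ the weight $a\sigma+m$. Then $\vol(M)=\iint\re^{-a\sigma-m}\varrho(a,m)\,da\,dm$ for a log-concave function $\varrho\geq 0$. Moreover, integrating a log-concave function over one of its variables yields a log-concave function.
\end{theorem}

\subsection{Localized Classes}

Let $\bC^*$ act on a scheme, let $B$ be a connected component of the fixed locus, and let $\alpha$ be an invariant cycle. We write $\alpha_B$ for the component of $\alpha$ on $B$ under the localization isomorphism \cite{EG}, with the equivariant parameter set to $1$. We regard $\alpha_B$ as a Borel-Moore class, or as a cohomology class if $B$ is smooth. It is compatible with proper pushforward and with equivariant specialization. In particular, it depends only on the normal cone along $B$.

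For a vector bundle $E$ with Chern roots $\epsilon_i$, put $\eu(E,j):=\prod_i(\epsilon_i+j)$. Passing to the total space of $E$, with fiber coordinates of weight $j\neq0$, divides the localized class by $\eu(E,j)$. If $y$ is a nonzero function of weight $j\neq0$ on an invariant variety $A$, then
\begin{equation}\label{eq:cut}
[A]_B=\tfrac1j\,[\mathrm{div}(y)]_B.
\end{equation}

\section{Jet Schemes and the Gauss Limit}\label{sec:jets}

Let $\hX\subset V\setminus0$ be the punctured cone over $X$. Its tangent spaces form a subbundle $\hT\subset V\otimes H$, which is an extension of $T_X$ by $\cO_X$. The quotient $\cN$ is the normal bundle of $X$. Choose $\delta\geq2$ such that the forms of degree $\delta$ vanishing on $X$ generate its ideal sheaf, and let $F=(F_1,\dots,F_s)$ be a basis for these forms.

Define $M_k\subset V^k$ to be the closure of
\[
\Big\{x=\sum_{j<k}x_jz^j\;:\;x_0\neq0,\ F(x)\equiv0\bmod z^k\Big\}.
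\]
It is an irreducible cone of dimension $(n+1)k$. Giving $x_j$ the weight $\sigma+j$, we obtain a rational function
\[
\Gamma_k(\sigma):=(k-1)!^{\,n+1}\,k^{r\sigma}\,\vol_\sigma(M_k)
\]
up to the exponential factor $k^{r\sigma}$. The main result of this paper is the following.

\begin{theorem}\label{thm:main}
The function $Z$ is positive and log-concave on $\bR$. For $\mathrm{Re}\,\sigma>0$, the limit $\Gamma_X(\sigma):=\lim_{k\to\infty}\Gamma_k(\sigma)$ exists, and
\[
\Gamma_X(\sigma)=\int_\bR\re^{-\sigma t}Z(t)\,dt.
\]
\end{theorem}

\subsection{Reduction to the Poles}

Loop rotation $z\mapsto\tau z$ acts on $\bP(M_k)$. The fixed points are of the form $x=z^dp$ with $0\leq d<k$ and $[p]\in\bP(V)$. If $\delta d<k$, then $[p]\in X$. Let $\varepsilon_{k,d}$ be the localized class of $[\bP(M_k)]$ on the $d$th fixed locus, where $x_j$ has weight $j-d$. Then
\begin{equation}\label{eq:poles}
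\vol_\sigma(M_k)=\sum_{d=0}^{k-1}\int\frac{\varepsilon_{k,d}}{\sigma+d-H}.
\end{equation}
Indeed, for a coordinate subspace this is the partial fraction expansion, and the general case follows by degeneration. For $\delta d<k$, set
\[
\zeta_{k,d}:=(k-1)!^{\,n+1}\,k^{r(H-d)}\,\varepsilon_{k,d}\in H^*(X,\bR).
\]

\begin{proposition}\label{prop:local}
Fix a norm on $H^*(X,\bR)$. There is a constant $C_0$ such that:
\begin{enumerate}
\item $\|\zeta_{k,d}\|\leq C^dd^{-rd}$ whenever $1\leq d\leq k/C_0$;
\item for each $d\geq 0$, we have $\lim_{k\to\infty}\zeta_{k,d}=\hG_X\,J_d(-1)$.
\end{enumerate}
\end{proposition}

The case $d=0$ is immediate. The variety $\bP(M_k)$ is smooth along the constant jets, so $\varepsilon_{k,0}=\prod_{j=1}^{k-1}\eu(\hT,j)^{-1}$. Since $c_1(\hT)=rH$, Gauss's formula gives
\begin{equation}\label{eq:gauss}
\lim_{k\to\infty}\frac{(k-1)!^{\,n+1}\,k^{rH}}{\prod_{j=1}^{k-1}\eu(\hT,j)}=\hG_X.
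\end{equation}
The case $d\geq1$ is proved in Sections \ref{sec:arcs}--\ref{sec:maps}. To deduce the theorem, we also need a bound for large $\sigma$, which we obtain by attaching a rational curve to a jet. Because $X$ is Fano, it contains a free rational curve. Let $a$ be its degree.

\begin{lemma}\label{lem:glue}
For each $\sigma>0$, we have $\Gamma_{k-\delta a}(\sigma+a)\leq(1+o(1))\,(\sigma+a)^{ra}\,\Gamma_k(\sigma)$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Set $k'=k-\delta a$. Substitute $\tau^{a-j}x_j$ for $x_j$ when $j<a$, and let $M^0$ be the flat limit of $M_k$ at $\tau=0$. Write $f=\sum_{j\leq a}x_jz^j$ and $y=\sum_{j\geq a}x_jz^{j-a}$. The initial forms of the coefficients of $F(x)$ show that $F(f)=0$ and $F(y)\equiv0\bmod z^{k'}$ on $M^0$.

Among the solutions $(f,\,y\bmod z^{k'})$ of these equations, consider the open set $U$ where $f$ defines a free map $\bP^1\to X$ of degree $a$. It is smooth over the space of jets on $\hX$, of relative dimension $h^0(f^*\hT(-\infty))=ra$.

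We claim that $U$ lies in the image of $M^0$. Extend $y$ to a formal arc, and glue it to $f$ by identifying $0$ on the disc with $\infty\in\bP^1$. Since $H^1(\bP^1,f^*\hT)=0$, the resulting map extends to the smoothing $\eta z=\tau$ of the node, where $\eta$ is the coordinate at $\infty$. We obtain a series $\sum_{j<a}x_j(\tau)\eta^{a-j}+\sum_{j\geq a}x_j(\tau)z^{j-a}$ annihilated by $F$. Multiplying by $z^a$ gives a $\bC((\tau))$-point of $M_k$ whose rescaled limit is $(f,y)$, proving the claim.

Hence some component $M^1$ of $M^0$ dominates a component of $U$. The ring $\cO(M^1)$ then contains a polynomial ring over $\cO(M_{k'})$ in $ra$ coordinates of order $j<a$ and $(n+1)\delta a-ra$ coordinates of order $j\geq k'+a$. Comparing graded dimensions,
\[
\vol_\sigma(M_k)\geq\vol_\sigma(M^1)\geq\frac{\vol_{\sigma+a}(M_{k'})}{(\sigma+a)^{ra}\,(\sigma+k)^{(n+1)\delta a-ra}}.
\]
Inserting the normalizing factors proves the lemma.
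\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:local}]
By Theorem \ref{thm:logconcave}, for $k\geq2$ we can write $\Gamma_k(\sigma)=\int_\bR\re^{-\sigma t}Z_k(t)\,dt$ with $Z_k\geq0$ log-concave. Laplace inversion shows that, for $t>-r\log k$,
\[
Z_k(t)=\sum_{d=0}^{k-1}R_{k,d}(t),\qquad R_{k,d}(t):=\Res_{\sigma=-d}\;\re^{\sigma t}\,\Gamma_k(\sigma).
\]
For $d\leq k/C_0$, equation \eqref{eq:poles} gives $R_{k,d}=\int_X\re^{t(H-d)}\zeta_{k,d}$.

For $d>k/C_0$, we apply \eqref{eq:monomial} on the circle $|\sigma+d|=\frac12$. B\'ezout's inequality gives $\deg M_k\leq\delta^{Nk}$. Each order $j$ occurs at most $N$ times in $S$, so $\prod_S|\sigma+j|\geq C^{-k}k^{(n+1)k}$. Thus $|\Gamma_k(\sigma)|\leq C^kk^{-rd}\leq C^dd^{-rd}$ on the circle. Combining the two ranges, we have
\[
|R_{k,d}(t)|\leq C^dd^{-rd}\,(1+|t|)^n\,\re^{-dt+|t|/2}\qquad(1\leq d<k).
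\]
By dominated convergence, $Z_k\to Z$ pointwise on $\bR$. We also see that $Z_k(t)\leq C(1+t)^n$ for $t\geq0$.

It follows that $Z$ is nonnegative and log-concave. It is analytic, and it grows like $t^n\int_XH^n/n!$ as $t\to+\infty$. Therefore it is positive everywhere.

Choose $t_0<t_1$ with $Z(t_0)<Z(t_1)$. By log-concavity, there is a $\sigma_0>0$ such that $Z_k(t)\leq C\re^{\sigma_0t}$ for all $t\leq t_0$ and all large $k$. Hence $\Gamma_k(\sigma_0/2)$ is bounded in $k$. By Lemma \ref{lem:glue}, so is $\Gamma_k(\sigma_0/2+ma)$ for every $m\geq0$. The functions $\re^{-\sigma t}Z_k(t)$ therefore have uniformly small tails whenever $\mathrm{Re}\,\sigma>0$, and their integrals converge to that of $\re^{-\sigma t}Z(t)$.
\end{proof}

\subsection{The Landau-Ginzburg Point}

Let $Q\subset X$ be a smooth anticanonical hypersurface, so that $\hG_Q=\hG_X/\Gamma(1+rH)$. By the quantum Lefschetz theorem \cite{CG}, the coefficients of its $I$-function are
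\[
I_d(z):=J_d(z)\prod_{j=1}^{rd}(rH+jz).
\]

\begin{corollary}\label{cor:lg}
The period
\[
\Pi(\ft):=\pi r\int_Q\hG_Q\,\frac{\sin\pi H}{\sin\pi rH}\sum_{d\geq0}(-1)^{(r+1)d}\,\ft^{\,r(H-d)}I_d(-1),
\]
defined for $\ft\gg0$, continues analytically along the positive real axis to $\ft=0$. Its Taylor series there is
\[
\Pi(\ft)=\sum_{m\geq1}(-1)^{m-1}\sin\left(\frac{\pi m}{r}\right)\Gamma_X\left(\frac mr\right)\frac{\ft^m}{(m-1)!}.
\]
\end{corollary}

\begin{proof}
As in \cite{GI}, we pass from $X$ to $Q$ by a Laplace transform. Lemma \ref{lem:glue} gives $\Gamma_X(\sigma+a)\leq(\sigma+a)^{ra}\Gamma_X(\sigma)$, and hence $\Gamma_X(m/r)\leq C^mm!$. With $v=\re^{-t/r}$, Theorem \ref{thm:main} reads $\Gamma_X(m/r)=r\int_0^\infty v^{m-1}Z\,dv$. Since $Z>0$, the function
\[
L(\ft):=r\ft\int_0^\infty\re^{-\ft v}Z\,dv
\]
is holomorphic on a half-plane $\mathrm{Re}\,\ft>-1/C$, with Taylor series $\sum_m(-1)^{m-1}\Gamma_X(m/r)\ft^m/(m-1)!$.

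Termwise integration, justified by Proposition \ref{prop:local}, gives for large $\ft$
\[
L(\ft)=r\sum_d\int_X\Gamma(1+rd-rH)\,\ft^{\,r(H-d)}\,\hG_X\,J_d(-1).
\]
Using $\Gamma(1-rH)\Gamma(1+rH)=\pi rH/\sin\pi rH$ and $[Q]=rH$, we find
\[
\Pi(\ft)=\frac{L(\re^{\pi\ri/r}\ft)-L(\re^{-\pi\ri/r}\ft)}{2\ri}.
\]
Both rays lie in the half-plane because $r\geq2$.
\end{proof}

\begin{remark}
For $X=\bP^4$, we have $\Gamma_X(\sigma)=\Gamma(\sigma)^5$. The parts of the Taylor series with $m\equiv1,2,3,4\bmod5$ are then constant multiples of the four components of $\ft I^{LG}(\ft,z)$ in \cite{CR,GR}.
\end{remark}

\section{Interlude on Formal Arcs}\label{sec:arcs}

From now on, we assume $1\leq d\leq k/C_0$, with $C_0$ large. Our goal in this section is to replace the germ of $M_k$ at the $d$th fixed locus by a model with only $O(d)$ variables. It will be essential that $k$ enters the equations of the model through exactly $d$ of these variables.

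\subsection{Lowering the Order of Contact}

Let $\mathcal W\subset V\times\bC^s\times\bA^1$ be the closure of $\{(x,g,u):F(x)=ug,\ u\neq0\}$. Over $x\neq0$, it is the deformation of $V\setminus0$ to the normal bundle of $\hX$. Let $Y:=\mathcal W\times V^*$, with last coordinate $\ell$, and set $w=\langle\ell,x\rangle$. The map $(w,u):Y\to\bA^2$ is smooth where $x\neq0$.

Let $W\cong\bA^d$ be the space of monic polynomials $w(z)$ of degree $d$. Given $w\in W$ and a polynomial $u(z)$, an \emph{arc over $(w,u)$} is a triple $y=(x,g,\ell)$ of power series defining an arc in $Y$ that lifts $(w(z),u(z))$. We work modulo the constant rescalings $(\tau x,\tau^\delta g,\tau^{-1}\ell)$. We assign weights to the coefficients of $z^j$ by
\[
\wt(x_j)=\wt(w_j)=j-d,\qquad\wt(\ell_j)=j,\qquad\wt(g_j)=k+j-\delta d,\qquad\wt(u_j)=j-k.
\]
The \emph{base arcs} are given by $w=z^d$ and $y=(z^dp,0,\ell_0)$, where $p\in\hX$ and $\langle\ell_0,p\rangle=1$.

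\begin{lemma}\label{lem:flow}
There is an integer $e\geq 1$, depending only on $Y$, with the following property. Let $\phi(w)$ be the remainder of $z^k$ modulo $w^e$. Then the spaces of pairs $(w,y)$ with $u=z^k$ and with $u=\phi(w)$ have equivariantly isomorphic formal neighborhoods of the base arcs, by an isomorphism that preserves $w$.
\end{lemma}

\begin{proof}
The affine variety $Y\cap\{w\neq0\}$ is smooth over $\bA^2$, so the vector field $\partial/\partial u$ lifts to it. Clearing denominators gives a derivation $\partial$ of $\cO(Y)$ with $\partial w=0$ and $\partial u=w^e$. We may take $\partial$ to be homogeneous for the three scaling actions on $Y$, which scale $x$, $\ell$, and $u$.

The polynomial $\theta=(\phi(w)-z^k)/w^e$ lies in the ideal $(z,w_0,\dots,w_{d-1})$. Thus, for an arc $\gamma$ infinitesimally near the base arcs, the formula
\[
\gamma'(G)=\sum_{m\geq0}\frac{\theta^m}{m!}\gamma(\partial^mG),\qquad G\in\cO(Y),
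\]
converges and defines another arc. It preserves $w$ and changes $u$ by $\theta w^e$. The transformation is equivariant, and $-\theta$ gives its inverse. It fixes the base arcs, because it sends them to fixed arcs and changes them only in orders at least $k-ed>d$.
\end{proof}

\subsection{The Finite-Dimensional Model}

We now apply Drinfeld's proof \cite{Drinfeld} of the Grinberg-Kazhdan theorem. That proof requires choices, and we allow all of them at once in order to retain the cohomology of $X$. A choice $\lambda$ consists of splittings of the following four vector spaces:
\begin{itemize}
\item $V=V'\oplus V''$, with $\dim V''=c$;
\item $V^*=(V^*)'\oplus(V^*)''$, with $(V^*)''$ spanned by one covector $\mu$;
\item the span of the $F_i$, with a distinguished summand of dimension $c$;
\item the space of syzygies $\sum a_iF_i=0$ of a fixed large degree, with a distinguished summand of dimension $s-c$.
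\end{itemize}
These choices form a smooth affine variety $\Lambda$. Write $y=(y',y'')$ accordingly, where $g'$ consists of the $c$ components of $g$ belonging to the distinguished forms. Let $\cE=0$ denote the system
\[
F_i(x)=ug_i\ \ (c\text{ equations}),\qquad\sum_ia_i(x)g_i=0\ \ (s-c\text{ equations}),\qquad\langle\ell,x\rangle=w.
\]
It holds on $Y$. The square matrix $\cE_{y''}=\partial\cE/\partial y''$ is block triangular, and its determinant $\Delta(x)$ is a form in $x$ alone, of degree $D\geq\delta$. Where $\Delta\neq0$, the variety $Y$ is a union of connected components of the smooth scheme $\{\cE=0\}$.

Let $B$ be the space of pairs consisting of a base arc and a choice $\lambda$ with $\Delta(p)\neq0$. The syzygies of large degree span the kernel of $\bC^s\to\cN_p^*$. Hence the condition $\Delta(p)\neq0$ says that each distinguished summand is complementary to a subspace determined by $p$. It follows that $B\to X$ is an iterated affine bundle, and we identify $H^*(B)=H^*(X)$. Note that $B$ is independent of $d$ and $k$.

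Put $b=Dd$. Let $\cY$ be the scheme of tuples
\[
(\lambda,\ w,\ u,\ q,\ y'\bmod q^3,\ y''\bmod q^2),
\]
where $\deg u<ed$ and $q$ is monic of degree $b$, such that
\begin{equation}\label{eq:model}
\Delta\equiv0\bmod q,\qquad\cE\equiv0\bmod q^2,\qquad\mathrm{adj}(\cE_{y''})\,\cE\equiv0\bmod q^3,
\end{equation}
and $\Delta/q$ is invertible modulo $q$. We represent $y'$ and $y''$ by polynomials of degrees less than $3b$ and $2b$, and we remove the rescaling by imposing $\langle\mu,x_d\rangle=1$. As $\lambda$ varies, the coefficients take values in vector bundles on $\Lambda$. We embed these bundles, once and for all, in trivial ones.

Write $\hO$ for the $q$-adic completion of the polynomial ring in $z$. The following is Drinfeld's argument.

\begin{lemma}\label{lem:newton}
Over any base ring, given a point of $\cY$ and any lift of $y'$ to $\hO$, there is a unique lift of $y''$ to $\hO$ satisfying $\cE=0$. Solutions infinitesimally near $B$ are arcs in $Y$. For the polynomial lift of $y'$, the solution lies in $Y$ over a Zariski neighborhood of $B$.
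\end{lemma}

\begin{proof}
Replace $y''$ by $y''+q^2\eta$, multiply $\cE$ by the adjugate matrix, and divide by $q^3$. Since $\Delta$ is not a zero divisor, we obtain the equivalent equation
\[
q^{-3}\mathrm{adj}(\cE_{y''})\,\cE+(\Delta/q)\,\eta+q\cdot(\text{polynomial in }\eta)=0,
\]
which has a unique $q$-adic solution.

Near a point of $B$, the ideal of $Y$ is multiplied into $(\cE)$ by a function that is not identically zero along the base arc. On an infinitesimal deformation of the arc, this function is not a zero divisor, which proves the second claim. Finally, the $q$-adic digits of the equations of $Y$ generate a coherent ideal on $\cY$. It vanishes in the completion along $B$, and hence near $B$.
\end{proof}

We freely shrink $\cY$ around $B$, and we discard components that miss $B$. All such operations can be performed invariantly under loop rotation and under $(u,g)\mapsto(\tau u,\tau^{-1}g)$. We view points of $\cY$ as $q$-adic arcs in $Y$ for which $y'$ is a polynomial of degree less than $3b$.

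Define $\cZ:=\cY\cap\{u=0,\ g=0\}$. The \emph{base divisor} of a point is the greatest common divisor of the components of $x$ in $\hO$. Let $\cY^\circ$ and $\cZ^\circ$ be the open sets where the base divisor is trivial, and put
\[
\rho:=3b(n+N)-(n+2-r)d-1+\dim\Lambda.
\]

\begin{lemma}\label{lem:dim}
The scheme $\cY^\circ$ is smooth over the space of pairs $(w,u)$, and $\cZ^\circ$ is smooth over $W$ of relative dimension $\rho$. The locus in $\cZ$ where the base divisor has degree $\beta$ has fibers over $W$ of dimension at most $\rho-(r-1)\beta$.
\end{lemma}

\begin{proof}
Since $Y\to\bA^2$ is smooth where $x\neq0$, an arc without base points lifts along any nilpotent thickening of $(\lambda,w,u)$. The factor $q$ of $\Delta$ lifts uniquely, and truncating the lifted arc lifts the point of $\cY$. This proves smoothness for $\cY^\circ$, and the same argument applies to $\cZ^\circ$.

Let $R$ be the product of $\mu$ with the determinant of $\hT\to V'\otimes H$. It is a homogeneous function on $\hX$ of degree $n+2-r\geq1$, and it divides $\Delta$. We claim that $R(x(z))$ has exactly $(n+2-r)d$ zeros in $\hO$, at every point of $\cZ$ near $B$. A large power $R^m$ is a polynomial, and it divides a power of $\Delta$ in the coordinate ring of the cone. Hence $\hO/(R^m(x))$ is finite over $\cZ$. It is flat because $R^m(x)$ is a non-zero-divisor on each fiber. Its degree can therefore be computed on $B$, which proves the claim.

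Now fix $\lambda$ and $w$. The base divisor $h$ divides $w$, so there are finitely many possibilities for it. Fix $h$, of degree $\beta$, and write $x=hx^\flat$. A tangent vector to this reduced stratum has the form $(h\xi,\dot\ell)$, where $\xi$ is tangent to $\hX$ along $x^\flat$ and
\[
\langle\dot\ell,x^\flat\rangle+\langle\ell,\xi\rangle=0.
\]
The $\hO$-module of such pairs injects into $\hO^{n+N}$ by taking primed components. The cokernel is killed by $hR(x^\flat)$, and hence by $q$. The determinant of the injection is $h^{n+1}R(x^\flat)$, so the cokernel has length
\[
(n+1)\beta+(n+2-r)(d-\beta)=(n+2-r)d+(r-1)\beta.
\]
The vectors whose primed components are polynomials of degree less than $3b$ thus form a space of dimension $3b(n+N)$ minus this length. Subtracting $1$ for the rescaling and adding $\dim\Lambda$ gives the bound. When $\beta=0$, we have computed the full tangent space.
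\end{proof}

\subsection{Comparing Localized Classes}

Let $M'$ be the scheme-theoretic closure of $\{w(0)\neq0\}$ in $\cY\cap\{u=\phi(w)\}$. Let $p^\perp$ denote the kernel of $V^*\otimes H^{-1}\to\cO_X$, and define
\[
\kappa:=c\,(3b-(\delta-1)d)+(n+1-r)d,\qquad
P_d:=\prod_{j=1}^{3b-1}\eu(p^\perp,j)\prod_{j=1}^{3b-d-1}\eu(\hT,j).
\]

\begin{lemma}\label{lem:compare}
Near $B$, the scheme $M'$ has pure dimension $\rho+d+\kappa$. Moreover,
\[
\zeta_{k,d}=A_{k,d}\,P_d\,k^\kappa\,[M']_B,
\]
where $\|A_{k,d}\|\leq C^d$ and $A_{k,d}\to\hG_X$ as $k\to\infty$. We also have $\|P_d\|\leq C^dd^{\rho+d-rd}$.
\end{lemma}

\begin{proof}
We describe the two formal neighborhoods in Lemma \ref{lem:flow}, after multiplying by $\Lambda$.

Suppose first that $u=z^k$. Then $g=F(x)/z^k$ is determined by $x$, and the only condition on $x$ is $F(x)\equiv0\bmod z^k$. By Weierstrass preparation, the pair $(\ell,w)$ amounts to a series $\ell$ up to units. We may normalize this series by $\langle\ell(z),x_d\rangle=1$. Thus we obtain the jet scheme, with the additional weight-zero parameters $(\ell_0,\lambda)$, together with free variables in the bundles
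\[
V\otimes H\ \ (\text{weights }\geq k-d),\qquad p^\perp\ \ (\text{weights }\geq1).
\]
Each weight in the indicated range occurs once. Up to a unit, $w(0)=\langle\ell_0,x_0\rangle$. Removing the $w(0)$-power torsion therefore replaces the jet scheme by $\bP(M_k)$.

Suppose next that $u=\phi(w)$. By Weierstrass division and Lemma \ref{lem:newton}, we obtain $\cY\cap\{u=\phi(w)\}$ together with free variables, namely the quotient of $y'$ by $q^3$. Over $B$, these lie in the bundles
\[
\hT\ \ (\text{weights }\geq3b-d),\qquad p^\perp\ \ (\text{weights }\geq3b),\qquad\cN\ \ (\text{weights }\geq k+3b-\delta d).
\]
Removing the $w(0)$-power torsion gives $M'$.

Now pass to the normal cones along $B$. On both sides, set to zero all linear coordinates whose weight exceeds a sufficiently large bound. The result is an equivariant isomorphism between cones of finite type. Comparing dimensions gives $\dim M'=\rho+d+\kappa$. Comparing localized classes, and using $V\otimes H=\hT+\cN$ in $K$-theory, gives
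\[
\varepsilon_{k,d}=[M']_B\,\frac{\prod_{j=1}^{3b-1}\eu(p^\perp,j)\,\prod_{j=k-d}^{k+3b-\delta d-1}\eu(\cN,j)}{\prod_{j=3b-d}^{k-d-1}\eu(\hT,j)}.
\]
This is the stated formula, with
\[
A_{k,d}=\frac{(k-1)!^{\,n+1}\,k^{r(H-d)-\kappa}}{\prod_{j=1}^{k-d-1}\eu(\hT,j)}\prod_{j=k-d}^{k+3b-\delta d-1}\eu(\cN,j).
\]
The powers of $k$ cancel by the definition of $\kappa$, so the claims about $A_{k,d}$ follow from \eqref{eq:gauss}. Finally, $P_d$ is a product of $\rho+d-rd+O(1)$ factors, each of size at most $Cd$.
\end{proof}

\section{Jets of High Order}\label{sec:limit}

In this section, we bound $[M']_B$ uniformly and compute its limit. The hypothesis $r\geq2$ enters through Lemma \ref{lem:dim}, which makes base points negligible.

\begin{proposition}\label{prop:limit}
We have $\|k^\kappa[M']_B\|\leq C^dd^{-\rho-d}$. For fixed $d$,
\[
\lim_{k\to\infty}k^\kappa[M']_B=\big[\,\overline{\cZ^\circ}\,\big]_B.
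\]
\end{proposition}

\subsection{A B\'ezout Estimate}

The coordinates on $M'$ are the coordinates of $\lambda$ and the coefficients of $w$, $q$, and $y$. There are at most $Cd$ of them. Those of weight zero embed $B$ in a fixed affine space. We divide the others into three groups:
\begin{itemize}
\item[($G$)] the coefficients of $g$, whose weights lie in $[k/2,2k]$;
\item[($W$)] the coefficients $\omega_1,\dots,\omega_d$ of $w$, where $\omega_i=w_{d-i}$ has weight $-i$;
\item[($E$)] the rest, whose weights are nonzero integers, each occurring at most $C$ times.
\end{itemize}
Given a set $S=S_G\sqcup S_W\sqcup S_E$ of these coordinates, complete it by general linear forms in the weight-zero coordinates to a map $M'\to\bA^{\dim M'}$. Let $n_S$ be the number of points in a general fiber.

\begin{lemma}\label{lem:bezout}
With $j=d-|S_W|$, we have
\[
n_S\leq \frac{C^d\,k^j}{\prod_{\omega_i\notin S_W}i}.
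\]
\end{lemma}

\begin{proof}
Introduce the quotients in \eqref{eq:model} as auxiliary unknowns. The model is then defined by equations of degree at most $C$ in at most $Cd$ variables. A general fiber avoids $\{w(0)=0\}$, so its points are isolated solutions of these equations, once we set $u=\phi(w)$, fix the coordinates in $S$, and impose the linear conditions.

For each $\omega_i\notin S_W$, substitute $\omega_i=v_i^i+c_i$ with a general constant $c_i$. This multiplies the number of solutions by $\prod i$. The coefficients of $\phi(w)$ have weighted degree at most $k$ in $w$, so they have degree at most $k$ in the variables $v_i$. The equations now have degree at most $Ck$ in the $j$ variables $v_i$, and degree at most $C$ in the $m\leq Cd$ remaining variables. By the bihomogeneous B\'ezout inequality, there are at most $\binom{j+m}{j}(Ck)^jC^m\leq C^dk^j$ isolated solutions.
\end{proof}

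\subsection{Degeneration to the Normal Cone}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
Rescaling $g$ identifies $M'$ with the analogous scheme for $u=\epsilon\phi(w)$. Let $K\subset\cY\cap\{u=0\}$ be the flat limit at $\epsilon=0$. It is the normal cone of $M'$ along $g=0$, so it is a cone over a subscheme of $\cZ$, and $[M']_B=[K]_B$.

By Lemma \ref{lem:dim}, the scheme $\{u=\epsilon\phi(w)\}\subset\cY^\circ\times\bA^1$ is smooth over $(w,\epsilon)$. In particular, the locus $\epsilon w(0)\neq0$ is dense in it. Consequently,
\[
[K]=[K_0]+[K_1],
\]
where $K_0$ is the closure of $\cY^\circ\cap\{u=0\}$, and $[K_1]$ is an effective cycle lying over $\cZ\setminus\cZ^\circ$. The variety $K_0$ does not depend on $k$. Over $\cZ^\circ$, it is a vector bundle of rank $\kappa$.

We compute $[K]_B$ by cutting with coordinate hyperplanes, in the manner of St\"uckrad and Vogel. Go through the coordinates of nonzero weight, first those in $G$, then those in $W$, and then those in $E$. If the current coordinate vanishes on a component of the current cycle, leave that component alone. Otherwise, apply \eqref{eq:cut} to it. The outcome is
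\begin{equation}\label{eq:sv}
[K]_B=\sum_S\frac{[B_S]}{\prod_{y\in S}\wt(y)},
\end{equation}
where $S$ records the coordinates at which a cut was made, and $B_S$ is an effective cycle on $B$ of dimension $\dim M'-|S|$.

We have $\deg B_S\leq n_S$. Indeed, let $(y,\pi):A\to\bA^1\times\bA^{\dim A-1}$ be a morphism from a variety on which $y\neq0$. The degree of $\pi$ on the cycle $\mathrm{div}(y)$ is at most the degree of $(y,\pi)$, by the fundamental inequality for extensions of a discrete valuation. We apply this to each cut, and also to the specialization $\epsilon\to0$. Since $B$ is a fixed variety, it follows that $\|[B_S]\|\leq Cn_S$.

Put $\nu=|S_E|+\dim B_S$. This is the dimension of the cycle after the groups $G$ and $W$ have been processed. At that stage, the cycle lies in the fiber of $\cZ$ over $w=z^d$. By Lemma \ref{lem:dim},
\begin{equation}\label{eq:nu}
\nu\leq\rho\ \text{ for all terms},\qquad\nu\leq\rho-1\ \text{ for terms coming from }K_1.
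\end{equation}
Each weight occurs at most $C$ times in $E$, and $m!\geq\re^{-d}d^m$ for all $m$. Hence
\[
\prod_{y\in S_E}|\wt(y)|\geq C^{-d}d^{\,\nu}.
\]
Also, $\dim M'=\rho+d+\kappa$ gives $j-|S_G|=\nu-\rho-\kappa$. By Lemma \ref{lem:bezout}, the term indexed by $S$ in \eqref{eq:sv} therefore has norm at most
\[
\frac{C^d\,k^{\,j-|S_G|}}{d!\;d^{\,\nu}}\;\leq\;C^d\,k^{-\kappa}\,d^{-\rho-d}\left(\frac dk\right)^{\rho-\nu}.
\]
There are at most $C^d$ sets $S$, so \eqref{eq:nu} proves the uniform bound. It also shows that $k^\kappa[K_1]_B=O(1/k)$ for fixed $d$.

It remains to consider $K_0$. Here the cutting process does not depend on $k$, and each weight in $G$ equals $k+O(1)$. Since $\dim\cZ\leq\rho+d$, at least $\kappa$ cuts are made in $G$. The terms with more than $\kappa$ cuts contribute $O(k^{-\kappa-1})$. The terms with exactly $\kappa$ cuts add up to $\overline{\cZ^\circ}$ with multiplicity one, because over $\cZ^\circ$ we are cutting a vector bundle by linear forms. Thus $k^\kappa[K_0]_B\to[\,\overline{\cZ^\circ}\,]_B$.
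\end{proof}

\section{Stable Maps Revisited}\label{sec:maps}

Rational curves have played no role in Sections \ref{sec:arcs} and \ref{sec:limit}. They appear when the base points of an arc are resolved.

\begin{proposition}\label{prop:maps}
We have $P_d\,\big[\,\overline{\cZ^\circ}\,\big]_B=J_d(-1)$.
\end{proposition}

\subsection{Arcs with Bubbles}

Let $\mathfrak B$ be the smooth Artin stack of tuples $(\lambda,w,\pi:\Sigma\to\bA^1,L)$. Here $\Sigma$ is the affine line with trees of rational curves attached, and $L$ is a line bundle of nonnegative degree on each rational curve, with a trivialization of $\det R\pi_*L$. There is a canonical map $\iota:L\to\cO_\Sigma$, which is an isomorphism away from the trees. Givental's contraction from stable graphs to quasimaps \cite{GiventalMirror} sends $f\in H^0(L\otimes V)$ to $\iota(f)$.

Let $\widetilde\cZ$ parametrize the following data, modulo constant rescaling:
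\begin{itemize}
\item a point of $\cZ$;
\item a point of $\mathfrak B$ with the same $(\lambda,w)$, whose trees lie over roots of $q$;
\item a section $f$ of $L\times^{\bC^*}\hX$ over the $q$-adic completion $\widehat\Sigma$, stable on the trees, with $\iota(f)=x$.
\end{itemize}

\begin{lemma}\label{lem:virtual}
The stack $\widetilde\cZ$ is Deligne-Mumford and proper over $\cZ$, and it carries an equivariant perfect obstruction theory. Over $\cZ^\circ$, the projection is an isomorphism and the obstructions vanish.
\end{lemma}

\begin{proof}
Locally on $\cZ$, choose a polynomial $x^\sharp\equiv x\bmod q^2$ with no base points on $\bP^1$ away from the roots of $q$. Since $q$ is a unit multiple of $\Delta(x)$, it lies in the ideal generated by the components of $x$. Hence $x^\sharp=\gamma x$ for some $\gamma\in GL(V\otimes\hO)$ with $\gamma\equiv1\bmod q$.

Multiplication by $\gamma$ identifies stable maps to $\bP(V)$ contracting to $x$ with those contracting to $x^\sharp$. The latter are parametrized by a base change of Givental's contraction for $\bP(V)$, which is proper and Deligne-Mumford. The stack $\widetilde\cZ$ is the closed substack where the map factors through $X$. Over $\cZ^\circ$ there are no trees, so the projection is an isomorphism there.

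Relative to $\mathfrak B$, and before dividing by the rescaling, we deform $f$ and $\ell$ subject to two linear conditions on first-order deformations. The first comes from $\langle\ell,x\rangle=w$. The second says that $(x',\ell')$ has components in the space $\mathrm{Pol}$ of polynomials of degree less than $3b$. The deformation of $q$ is then determined. As $L\times^{\bC^*}\hX$ is smooth over $\Sigma$, the usual deformation theory of sections \cite{BF} gives an obstruction theory, whose tangent complex is the total complex of
\begin{equation}\label{eq:tangent}
R\Gamma(\widehat\Sigma,f^*\hT)\oplus(V^*\otimes\hO)\longrightarrow\hO\oplus(\hO/\mathrm{Pol})^{n+N}.
\end{equation}

We check that this complex is perfect. For $\eta\in\hO^{n+N}$, Cramer's rule gives a variation of $(x,\ell)$ that is tangent to the equations and has primed components $\Delta(x)\eta$. Its $x$-component is homogeneous of degree $D\geq1$ in $x$, so it lifts to a variation of $f$. Those with $\eta\in q^2\hO^{n+N}$ map isomorphically onto $(\hO/\mathrm{Pol})^{n+N}$. After dividing by this acyclic subcomplex, what remains is a perfect complex of $\hO$-modules that is exact away from $q=0$. It is therefore perfect over the base.

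At each point, the cohomology of \eqref{eq:tangent} lies in degrees $0$ and $1$. When there are no base points, the map in \eqref{eq:tangent} is surjective, so the obstructions vanish.
\end{proof}

\subsection{Virtual Localization}

\begin{proof}[Proof of Proposition \ref{prop:maps}]
A fixed point of $\widetilde\cZ$ over $B$ consists of a constant disc with a tree of degree $d$ attached at $z=0$. The fixed locus is therefore
\[
\bigsqcup_{H\cdot\beta=d}\M_{0,1}(X,\beta)\times_XB.
\]
Apply the normalization sequence at the node to \eqref{eq:tangent}, as in the localization on graph spaces in \cite{GiventalMirror}. The fixed part is the pullback of the standard obstruction theory of $\M_{0,1}(X,\beta)$. The moving part has the following pieces.
\begin{itemize}
\item Moving the node contributes $-1$, and smoothing it contributes $-1-\psi$.
\item Deformations of the disc contribute a copy of $\hT$ in each weight $j\geq1$. The one of weight $j$ changes $x_{d+j}$, so the polynomial condition removes those with $j\geq3b-d$.
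\item Deformations of $(\ell,w)$ preserving $\langle\ell,x\rangle=w$ contribute a copy of $p^\perp$ in each weight $j\geq1$. The polynomial condition removes those with $j\geq3b$.
\end{itemize}
The Euler class of the virtual normal bundle is thus $(-1)(-1-\psi)P_d$. The virtual dimension of $\widetilde\cZ$ is
\[
(n+rd-2)+(N-1+\dim\Lambda)+2+(n+1)(3b-d-1)+(N-1)(3b-1)=\rho+d.
\]

By Lemma \ref{lem:dim} and the hypothesis $r\geq2$, the complement $\cZ\setminus\cZ^\circ$ has dimension less than $\rho+d$. Lemma \ref{lem:virtual} then implies that the equivariant virtual class of $\widetilde\cZ$ pushes forward to $[\,\overline{\cZ^\circ}\,]$, however obstructed the trees may be. The virtual localization formula \cite{GP,CKL} now gives
\[
\big[\,\overline{\cZ^\circ}\,\big]_B=\frac1{P_d}\sum_{H\cdot\beta=d}\ev_*\left(\frac{[\M_{0,1}(X,\beta)]^\vir}{(-1)(-1-\psi)}\right)=\frac{J_d(-1)}{P_d}.\qedhere
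\]
\end{proof}

Lemma \ref{lem:compare} and Proposition \ref{prop:limit} give
\[
\|\zeta_{k,d}\|\leq C^d\,d^{\rho+d-rd}\,d^{-\rho-d}=C^dd^{-rd}.
\]
Together with Proposition \ref{prop:maps}, they also give $\zeta_{k,d}\to\hG_XJ_d(-1)$. This proves Proposition \ref{prop:local}, and with it Theorem \ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{AS} D. Anderson and A. Shah, \emph{Toric arc schemes and $q$-enumeration of lattice points}, arXiv:2302.03761.

\bibitem{AK} S. Arkhipov and M. Kapranov, \emph{Toric arc schemes and quantum cohomology of toric varieties}, Math. Ann. 335 (2006).

\bibitem{BF} K. Behrend and B. Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).

\bibitem{Braverman} A. Braverman, \emph{Instanton counting via affine Lie algebras I}, CRM Proc. Lecture Notes 38 (2004).

\bibitem{CPZ} L. Cassia, N. Piazzalunga, and M. Zabzine, \emph{From equivariant volumes to equivariant periods}, arXiv:2211.13269.

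\bibitem{CGYZ} H.-L. Chang, S. Guo, L. You, and H. Zhang, \emph{Conifold gap for the quintic threefold}, arXiv:2609.13921.

\bibitem{CKL} H.-L. Chang, Y.-H. Kiem, and J. Li, \emph{Torus localization and wall crossing for cosection localized virtual cycles}, Adv. Math. 308 (2017).

\bibitem{CR} A. Chiodo and Y. Ruan, \emph{Landau-Ginzburg/Calabi-Yau correspondence for quintic three-folds via symplectic transformations}, Invent. Math. 182 (2010).

\bibitem{CG} T. Coates and A. Givental, \emph{Quantum Riemann-Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).

\bibitem{Drinfeld} V. Drinfeld, \emph{On the Grinberg-Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem{EG} D. Edidin and W. Graham, \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. 120 (1998).

\bibitem{GGI} S. Galkin, V. Golyshev, and H. Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).

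\bibitem{GI} S. Galkin and H. Iritani, \emph{Gamma conjecture via mirror symmetry}, arXiv:1508.00719.

\bibitem{GiventalHG} A. Givental, \emph{Homological geometry and mirror symmetry}, Proceedings of the ICM (Z\"urich, 1994).

\bibitem{GiventalMirror} A. Givental, \emph{Equivariant Gromov-Witten invariants}, Int. Math. Res. Not. (1996).

\bibitem{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem{GJR} S. Guo, F. Janda, and Y. Ruan, \emph{All genus Landau-Ginzburg/Calabi-Yau correspondence for quintic 3-folds}, arXiv:2612.38690.

\bibitem{GR} S. Guo and D. Ross, \emph{The genus-one global mirror theorem for the quintic threefold}, arXiv:1703.06955.

\bibitem{IritaniGamma} H. Iritani, \emph{Mirror symmetric Gamma conjecture for Fano and Calabi-Yau manifolds}, arXiv:2307.15940.

\bibitem{Iritani} H. Iritani, \emph{Fourier analysis of equivariant quantum cohomology}, arXiv:2501.18849.

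\bibitem{Okounkov} A. Okounkov, \emph{Brunn-Minkowski inequality for multiplicities}, Invent. Math. 125 (1996).

\bibitem{Prekopa} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973).

\bibitem{Fermat} \emph{The all-genus LG/CY correspondence for Fermat hypersurfaces and diagonal quotients}, arXiv:2612.35375.

\end{thebibliography}

\end{document}
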